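\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{Z}_{\ge 0}}
\newcommand{\bL}{\mathsf{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}
\title{Gibbs states of the melting crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}

We determine all equilibrium states of an infinite stepped surface weighted by its volume. In other words, we classify the Gibbs measures on lozenge tilings of the whole plane with the weight $q^{\mathrm{volume}}$, for every fixed $q\ne1$. No invariance or growth condition is imposed. The extremal measures turn out to be indexed by a deterministic combinatorial object, a triple of infinite Young diagrams.

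The same object governs the local statistics in an arbitrary finite domain, and the long time behavior of the flip dynamics from an arbitrary initial surface. Our arguments use no exact formulas. They apply equally well to domino tilings and to square ice.

\subsection{}

Think of the points of $\Z^3$ as boxes, ordered coordinatewise. A stepped surface is the boundary of a set $S\subset\Z^3$ which, together with any box, contains all smaller ones. Seen from the direction $(1,1,1)$, it is a tiling of the plane by lozenges.

The volume of $S$ is infinite, but its change under a finite modification is not. A probability measure is called \emph{Gibbs} if, for every finite $\Lambda\subset\Z^3$,
\begin{equation}\label{DLR}
\Prob\big(S \,\big|\, S\setminus\Lambda\big)\propto q^{|S\cap\Lambda|}\,.
\end{equation}
Replacing $S$ by the reflection of its complement inverts $q$, so we take $0<q<1$. The model then describes a crystal that tends to melt.

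\subsection{}

For $q=1$, the ergodic translation-invariant Gibbs measures on tilings were classified by S.~Sheffield \cite{Shef}, see also \cite{KOS}. Away from the frozen cases, they are indexed by the slope. A.~Aggarwal \cite{Agg} proved the conjecture of \cite{CKP} that these measures give the local statistics of lozenge tilings of large domains.

For $q\ne1$, the slope is of no use. As we will see, every translation-invariant Gibbs measure is frozen, so the entire content of the problem lies in measures with no symmetry. Some of these are well known: plane partitions, skew plane partitions \cite{OR}, and plane partitions with three infinite legs, whose partition function is the topological vertex \cite{ORV}.

The closest classification theorem is due to V.~Gorin \cite{Gor}. He found the Gibbs measures on tilings of a half-plane with the Gelfand--Tsetlin boundary condition, using the asymptotics of symmetric polynomials; see also \cite{GO}. One dimension lower, for lattice paths in $\Z^2$, the corresponding measures are the blocking measures of the asymmetric exclusion process, which appear in T.~Liggett's classification \cite{Lig76}. To our knowledge, the problem for the whole plane has remained open.

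\subsection{}

Call $G\subset\Z^3$ a \emph{ground state} if no box can be removed from it. Ground states are the sets
\begin{equation}\label{triple}
G=\big\{x:\ (x_2,x_3)\in\lambda_1\ \text{ or }\ (x_3,x_1)\in\lambda_2\ \text{ or }\ (x_1,x_2)\in\lambda_3\big\}\,,
\end{equation}
where the $\lambda_i\subset\Z^2$ are Young diagrams extending to infinity, that is, arbitrary downward closed sets. Every $S$ contains a largest ground state $S^\circ$, which we call its \emph{core}.

Our main result, Theorem \ref{Th1}, says that the core is the only thing a Gibbs measure can remember. For every ground state $G$ there is exactly one Gibbs measure $\mu_G$ with core $G$, and these are all the extremal ones. The version for tilings, in which the absolute height is forgotten, is Theorem \ref{Th3}.

In the examples named above, there are finitely many places where a box can be added to $G$, and $S\setminus G$ is finite. This is not typical. If $\lambda_i=\{(a,b):a+b<0\}$ for all $i$, the surface fluctuates along three infinite interacting grooves, formed by the boxes $(t,-t,t)$, $t\ge0$, and their permutations.

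\subsection{}

Two further results come with the classification. Theorem \ref{Th2} is a fixed $q$ counterpart of the universality of local statistics. In \emph{any} finite domain, with \emph{any} boundary condition, the random surface near a point is described by one of the measures $\mu_G$. The error is exponentially small in the distance to the boundary, and $G$ is read off the lowest surface spanning the boundary.

Theorem \ref{Th4} concerns the dynamics in which boxes are removed at rate $1$ and added at rate $q$. Its relaxation was studied in \cite{GPR} for small $q$, and in \cite{CMT} for plane partitions and all $q<1$. We prove that from every initial condition $T$ it converges to $\mu_{T^\circ}$. In particular, all of its invariant measures are Gibbs.

\subsection{}

When $q$ is close to $1$, fluctuations are large and there is no small parameter. Two counts take its place. First, the part of $S$ above a given box, if finite, is a plane partition, and the number of plane partitions grows subexponentially. This count was used in \cite{CMT} to bound the excess volume. Here it confines the fluctuations to a neighborhood of the corners of the core. Second, a ground state has only $O(R)$ corners in a ball of radius $R$. The fluctuating part of the surface is therefore one-dimensional, and this rules out a phase transition.

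\section{Ground states}

\subsection{Crystals}

\subsubsection{}

It costs nothing to work in the following generality. A \emph{crystal} is a nonempty partially ordered set $X$ of \emph{boxes}, on which a lattice $\bL\cong\Z^3$ acts freely, preserving the order, with finitely many orbits. We write
$$
U_x=\{z\in X: z\ge x\}
$$
and require three properties.
\begin{itemize}
\item[(X1)] There is a set of pairs $y\prec x$, called \emph{bonds}, which is a finite union of $\bL$-orbits, such that $y<x$ if and only if an increasing chain of bonds leads from $y$ to $x$.
\item[(X2)] There are $v_1,\dots,v_k\in\bL$ such that $x<x+v_i$ for all $x$ and $i$, and each $U_x$ is a finite union of sets of the form $y+\N v_1+\dots+\N v_k$.
\item[(X3)] There is $u\in\bL$ such that $x<x+u$ for all $x$, and any two boxes satisfy $y\le x+nu$ for large $n$.
\end{itemize}
Since there are finitely many orbits, the boxes $y$ in (X2) may be taken within a bounded distance of $x$.

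Distances are measured in the graph of bonds, and $B_R$ denotes the closed ball of integer radius $R\ge1$ around a box $o$. The graph is connected, its degrees are bounded by a constant $\Delta$, and $|B_R|=O(R^3)$. None of our constants will depend on $o$.

\subsubsection{}

A \emph{configuration} is an order ideal $S\subset X$, meaning that $y\le x\in S$ implies $y\in S$. It suffices to check this on bonds. We allow $S=\varnothing$ and $S=X$, so that configurations form a compact space in the product topology.

The orbits of $u$ are called \emph{columns}. By (X3), a configuration other than $\varnothing$ and $X$ has a top box in every column, so it is a height function. By a \emph{tiling} we mean such a configuration taken modulo translation by $u$.

\subsubsection{}

The basic example is $X=\Z^3$, with the coordinate vectors as $v_i$ and $u=(1,1,1)$. Its tilings are the lozenge tilings of the plane.

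For dominoes, take
$$
X=\big\{(a,b,h)\in\Z^3:\ a\equiv\lceil h/2\rceil,\ \ b\equiv\lfloor h/2\rfloor \pmod 2\big\}\,.
$$
Bonds lead from $(a,b,h)$ to $(a\pm1,b,h+1)$ for even $h$, and to $(a,b\pm1,h+1)$ for odd $h$. The vectors $v_i=(\pm1,\pm1,2)$ generate $\bL$, and $u=(0,0,4)$. In (X2), the boxes $y$ are $x$ and its two upper neighbors. The height functions are those of W.~Thurston \cite{Thu}, and the finite ideals of $U_x$ are the pyramid partitions \cite{You}.

For square ice, take $X=\bL=\{(a,b,h):a+b+h\text{ even}\}$, with bonds given by the four vectors $v_i=(\pm1,0,1),(0,\pm1,1)$, and $u=(0,0,2)$. The heights of adjacent columns then differ by $\pm1$.

\subsection{The core}

For a configuration $T$ and a finite set $\Lambda\subset X$, let $T_\Lambda$ be the ideal generated by $T\setminus\Lambda$. This is the smallest configuration that agrees with $T$ outside $\Lambda$. It has no maximal element in $\Lambda$. As $\Lambda$ grows, it decreases to the \emph{core}
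$$
T^\circ=\bigcap_\Lambda T_\Lambda=\{x:\ T\cap U_x\text{ is infinite}\}\,.
$$
A \emph{ground state} is a configuration with no maximal element. By (X1) this is a closed condition, so ground states form a compact set $\cG$. A \emph{cylinder} in the direction $v_i$ is a configuration invariant under $\Z v_i$.

\begin{Lemma}\label{Lcore}
Every core is a ground state. Every ground state $G$ is its own core and has the form $G_1\cup\dots\cup G_k$, where $G_i$ is a cylinder in the direction $v_i$.
\end{Lemma}

\begin{proof}
Let $x\in T^\circ$. By (X2), for some $y\ge x$ infinitely many of the boxes $y+\sum n_iv_i$ lie in $T$. One of the $n_i$ is unbounded, and hence $x+\Z v_i\subset T$. So $T^\circ$ is the union of the cylinders $\{x: x+\Z v_i\subset T\}$. A union of cylinders has no maximal element. Conversely, any box of a ground state $G$ starts an infinite increasing chain in $G$, so $G=G^\circ$.
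\end{proof}

For $X=\Z^3$ this gives \eqref{triple}. The triple is unique if each $\lambda_i$ is taken as large as possible.

\subsection{Corners}

A \emph{corner} of a configuration is a minimal element of its complement, that is, a box that can be added. In $\Z^3$, the corners are the generators of a monomial module, and ground states are the quotients with no socle, compare \cite{MS}. A general surface may have of order $R^2$ corners in $B_R$. The following bound is the place where dimension three matters.

\begin{Lemma}\label{Lcorn}
There is a constant $\kappa$ such that every ground state has at most $\kappa R$ corners in any ball of radius $R$.
\end{Lemma}

\begin{proof}
By (X1) and (X3), there is $n_0$ such that $x-n_0u\le y$ for all bonds $y\prec x$. Let $x$ be a corner of $G=\bigcup G_i$. Any lower neighbor of $x$ lies in $G$. Hence, for some $i$,
\begin{equation}\label{typei}
x\notin G_i\,,\qquad x-n_0u\in G_i\,.
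\end{equation}
We count the corners satisfying \eqref{typei} for a given $i$. If $v_i$ is proportional to $u$, then $G_i$ is $\varnothing$ or $X$ by (X3), and there are none.

Otherwise $\Z u+\Z v_i$ has rank two, so $B_R$ meets $O(R)$ of its orbits. In an orbit $\{x_0+au+bv_i\}$, membership in $G_i$ depends only on $a$, and does so monotonically. Thus \eqref{typei} leaves at most $n_0$ values of $a$. Corners are pairwise incomparable, so each $a$ allows at most one value of $b$.
\end{proof}

\subsection{Local ground states}

To treat finite domains, we need a finite form of Lemma \ref{Lcore}.

\begin{Lemma}\label{Lext}
There is a constant $K_0$ with the following property. A configuration $H$ with no maximal element in $B_{K_0R}$ agrees on $B_R$ with some ground state.
\end{Lemma}

\begin{proof}
We first find an integer $M$ such that, for $x,z\in B_R$,
\begin{equation}\label{short}
z\le x+jv_i\ \text{ for some } j\quad\Longrightarrow\quad z\le x+MR\,v_i\,.
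\end{equation}
We may assume $j\ge0$. By (X2), $x+jv_i=y+\sum n_lv_l$, where $y\ge z$ is within a bounded distance of $z$. The vector $b=x-y\in\bL=\Z^3$ has norm $O(R)$. Split it into its positive and negative parts $b^\pm$. By Gordan's lemma, the nonnegative integer solutions $(n,j,b^+,b^-)$ of
$$
\sum n_lv_l-jv_i=b^+-b^-
$$
form a finitely generated monoid. Write our solution as a sum of generators and discard those with $b^+=b^-=0$. At most $\|b\|_1$ summands remain. They give a solution with the same $b$ and with $j=O(R)$, which proves \eqref{short}.

Now let $x\in H\cap B_R$. We can climb from $x$ along bonds inside $H$ until we leave $B_{K_0R}$. The endpoint has the form $y+\sum n_iv_i$, with $y\ge x$ within a bounded distance of $x$. If $K_0$ is large enough, then $n_i\ge MR$ for some $i=i(x)$, and so $x+MR\,v_i\in H$.

Let $G$ be the ideal generated by the lines $x+\Z v_{i(x)}$, $x\in H\cap B_R$. It is a ground state and contains $H\cap B_R$. By \eqref{short}, $G\cap B_R\subset H$.
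\end{proof}

\section{The structure of Gibbs measures}

\subsection{}

Fix $q<1$ and give each box an arbitrary weight
$$
0<w(x)\le q\,.
$$
For finite $\Lambda$, let $\mu_\Lambda^T$ be the probability measure on configurations $S$ that agree with $T$ outside $\Lambda$, in which $S$ has weight $\prod_{x\in S\cap\Lambda}w(x)$. A measure $\mu$ is Gibbs if its conditional law, given that $S=T$ outside $\Lambda$, is $\mu^T_\Lambda$. Equivalently,
\begin{equation}\label{Gibbs}
\mu=\int\mu_\Lambda^T\,d\mu(T)\qquad\text{for all finite }\Lambda\,.
\end{equation}
For $w\equiv q$ this is \eqref{DLR}. Constants below depend only on $X$ and $q$. In this section we prove the following two theorems.

\begin{Theorem}\label{Th1}
For every ground state $G$ there is a unique Gibbs measure $\mu_G$ under which $S^\circ=G$ almost surely. Every Gibbs measure has a unique representation
$$
\mu=\int_{\cG}\mu_G\,d\pi(G)\,,
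$$
and $\pi$ is the law of the core. The map $G\mapsto\mu_G$ is a homeomorphism of $\cG$ onto the set of extremal Gibbs measures.
\end{Theorem}

\begin{Theorem}\label{Th2}
There are constants $K,C,c>0$ with the following property. Let $T$ be any configuration and let $\Lambda$ be any finite set containing $B_{KR}$. Then $T_\Lambda$ agrees on $B_{5R}$ with a ground state. For every such ground state $G$,
$$
\big\|\mu_\Lambda^T-\mu_G\big\|_{B_R}\le Ce^{-cR}\,.
$$
\end{Theorem}

\noindent
Here $\|\cdot\|_{B_R}$ is the total variation distance between the laws of $S\cap B_R$.

\subsection{}

We call $S\cap U_x$ the \emph{cap} of $S$ over $x$. It is an ideal of $U_x$, and its removal leaves a configuration. Let $a_m$ be the maximum, over $x$, of the number of $m$-element ideals of $U_x$. For $\Z^3$, this is the number of plane partitions of $m$.

\begin{Lemma}\label{Lent}
We have $a_m=e^{o(m)}$.
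\end{Lemma}

\begin{proof}
An ideal $I\subset U_x$ with $m$ elements is determined by its maximal elements. Write each of them as $z=y+\sum n_iv_i$, as in (X2). All $n_i$ are less than $m$, so there are $O(m^k)$ candidates for $z$.

Let $t=\lceil m^{1/(k+1)}\rceil$. If $n_i\ge t$, then the line $z+\Z v_i$ contains at least $t$ boxes of $I$, and it contains no other maximal element. So at most $km/t$ maximal elements have some $n_i\ge t$. The number of the others is $O(t^k)$. Hence $\log a_m=O(m^{k/(k+1)}\log m)$.
\end{proof}

It follows that the numbers
$$
\eps_W=\sum_{m\ge W}a_m\,q^{m/2}\,,\qquad W\ge1\,,
$$
are finite and decay exponentially in $W$. We set $Z=1+\eps_1$ and $\beta=-\frac12\log q$.

\subsection{}\label{speel}

Let $S$ have the law $\mu^T_\Lambda$, and let $y_1,\dots,y_N$ be boxes outside $T_\Lambda$. Visit them in order. At $y_j$, remove what is left of the cap over $y_j$ if it has at least $W$ boxes, and do nothing otherwise. Let $D_W$ be the set of all removed boxes. At the end, fewer than $W$ boxes remain over each $y_j$. In particular, $D_1=S\cap\bigcup U_{y_j}$.

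\begin{Lemma}\label{Lpeel}
We have
$$
\mathbb{E}\,e^{\beta|D_W|}\le(1+\eps_W)^N\,,\qquad \Prob(D_1=\varnothing)\ge Z^{-N}\,.
$$
\end{Lemma}

\begin{proof}
Since $y_j\notin T_\Lambda$, the cap over $y_j$ lies in $\Lambda$. So $S\setminus D_W$ is again a configuration that agrees with $T$ outside $\Lambda$.

Fix the sets $I_1,\dots,I_N$ removed at the successive steps. Each $I_j$ is an ideal of $U_{y_j}$, either empty or of size at least $W$. On this event the map $S\mapsto S\setminus D_W$ is injective, and the weight of $S$ is at most $q^{\sum|I_j|}$ times the weight of its image. The event therefore has probability at most $q^{\sum|I_j|}$. Multiplying by $q^{-\sum|I_j|/2}$ and summing gives the first claim.

For $W=1$, the image lies in $\{D_1=\varnothing\}$. So the event has probability at most $q^{\sum|I_j|}\Prob(D_1=\varnothing)$, and summing gives the second claim.
\end{proof}

Two special cases will be used. For $N=1$ we get
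\begin{equation}\label{tail}
\Prob\big(|S\cap U_y|\ge m\big)\le Ze^{-\beta m}\,,\qquad y\notin T_\Lambda\,.
\end{equation}
Next, a minimal element of $S\setminus T_\Lambda$ is a corner of $T_\Lambda$ lying in $\Lambda$. If there are $N$ such corners, we take them as the $y_j$ and obtain
\begin{equation}\label{empty}
\Prob(S=T_\Lambda)\ge Z^{-N}\,.
\end{equation}

\subsection{}

The next lemma is the main step. We show that two independent samples are very likely to agree on an entire sphere. They can then be exchanged inside it, as in the uniqueness arguments of \cite{vdB,Shef}.

\begin{Lemma}\label{Lmain}
Suppose that $B_{5R}\subset\Lambda\cap\Lambda'$, and that $T_\Lambda$ and $T'_{\Lambda'}$ agree on $B_{5R}$ with the same ground state $G$. Then
$$
\big\|\mu^T_\Lambda-\mu^{T'}_{\Lambda'}\big\|_{B_R}\le Ce^{-cR}\,.
$$
\end{Lemma}

\begin{proof}
Choose $W$ so large that $4\kappa\eps_W\le\beta/(64W)$, and put
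$$
A=(4\kappa\eps_1+1)/\beta\,,\qquad p=32W(4\kappa+\Delta A)\,.
$$
We may assume $R\ge2W$. Then $n=\lfloor R/(2W)\rfloor$ is at least $R/(4W)$.

\smallskip
\emph{Step 1.} Let $S$ have the law $\mu_\Lambda^T$. Apply the procedure of Section \ref{speel} to the corners $y_1,\dots,y_N$ of $G$ in $B_{4R}$. By Lemma \ref{Lcorn}, $N\le4\kappa R$. Lemma \ref{Lpeel} and Markov's inequality give
$$
\Prob\big(|D_W|\ge n/8\big)\le e^{-\beta R/(64W)}\,,\qquad
\Prob\big(|D_1|\ge AR\big)\le e^{-R}\,.
$$
By \eqref{tail}, the probability that some box of $B_{4R}\setminus G$ has a cap of size at least $R$ is $O(R^3e^{-\beta R})$. Call $S$ \emph{typical} if none of these three events occurs.

For typical $S$, every $x\in(S\setminus G)\cap B_{3R}$ lies over one of the $y_j$. Indeed, descend from $x$ along bonds, staying outside $G$, for as long as possible. After $R$ steps we would reach a box of $B_{4R}\setminus G$ with a cap of size greater than $R$. So the descent stops earlier, at a corner of $G$ in $B_{4R}$. In particular,
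\begin{equation}\label{excess}
\big|(S\setminus G)\cap B_{3R}\big|\le|D_1|\le AR\,.
\end{equation}

\smallskip
\emph{Step 2.} For $j=1,\dots,n$, set $r_j=R+2Wj$ and consider the spheres and shells
$$
\Gamma_j=\{x:\dist(x,o)=r_j\}\,,\qquad \Lambda_j=\{x:|\dist(x,o)-r_j|<W\}\,.
$$
The shells are disjoint, and no bond joins two of them. They lie in $B_{3R}$, together with their neighbors. Given $S$ outside $\bigcup\Lambda_j$, its restrictions to the shells are therefore independent, with the laws $\mu^S_{\Lambda_j}$.

The smallest configuration for the $j$th of these laws satisfies
$$
T_\Lambda\subset S_{\Lambda_j}\subset S\,.
$$
Its restriction to $\Lambda_j$ depends only on $S$ on the two spheres bounding $\Lambda_j$, because a chain of bonds leaving the shell passes through one of them. Call $j$ \emph{good} if
\begin{itemize}
\item[(a)] $S_{\Lambda_j}$ agrees with $G$ on $\Gamma_j$, and
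\item[(b)] $S_{\Lambda_j}$ has at most $p$ corners in $\Lambda_j$.
\end{itemize}
Whether $j$ is good is determined by $S$ outside $\bigcup\Lambda_j$. If it is, then by \eqref{empty} the conditional probability that $S=G$ on $\Gamma_j$ is at least $Z^{-p}$.

\smallskip
\emph{Step 3.} We claim that a typical $S$ has at least $3n/4$ good indices.

If (a) fails, some $x\in\Gamma_j\setminus G$ starts an increasing chain of bonds in $S$ that leaves $\Lambda_j$. The first $W$ boxes of this chain lie in $\Lambda_j$. By Step 1, they all lie over one corner $y_i$, so one of them belongs to $D_W$. Since the shells are disjoint, (a) fails for at most $|D_W|\le n/8$ indices.

A corner of $S_{\Lambda_j}$ in $\Lambda_j$ is either a corner of $G$ or has a lower neighbor in $(S\setminus G)\cap B_{3R}$. By \eqref{excess}, the number of such corners, summed over $j$, is at most $(4\kappa+\Delta A)R$. Hence (b) fails for at most $R/(32W)\le n/8$ indices. This proves the claim.

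\smallskip
\emph{Step 4.} Let $S'$ be an independent sample of $\mu^{T'}_{\Lambda'}$. If both samples are typical, at least $n/2$ indices are good for both. Let $E$ be the event that $S=S'$ on some $\Gamma_j$. By Steps 1 and 2,
$$
1-\Prob(E)\le O(e^{-c'R})+\big(1-Z^{-2p}\big)^{n/2}\le Ce^{-cR}
$$
for suitable positive $c'$, $c$, and $C$.

On $E$, take the first such sphere and exchange $S$ and $S'$ inside it. Both remain configurations, since no bond joins the inside of a sphere to its outside. The boundary conditions, the product of the weights, and the set on which $S$ and $S'$ agree are all unchanged. So this is a measure-preserving involution of $E$, and it exchanges $S\cap B_R$ with $S'\cap B_R$. The two laws thus differ by at most $1-\Prob(E)$.
\end{proof}

\subsection{}

We can now prove both theorems. If $G$ is a ground state, then $G_\Lambda=G$ for all $\Lambda$. By Lemma \ref{Lmain}, the limit
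$$
\mu_G=\lim_{\Lambda\uparrow X}\mu^G_\Lambda
$$
exists. Taking $T'=G$ and $\Lambda'\uparrow X$ in that lemma, we get
\begin{equation}\label{local}
\big\|\mu^T_\Lambda-\mu_G\big\|_{B_R}\le Ce^{-cR}
\quad\text{if } B_{5R}\subset\Lambda \text{ and } T_\Lambda=G \text{ on } B_{5R}\,.
\end{equation}
Together with Lemma \ref{Lext}, this proves Theorem \ref{Th2}, with $K=5K_0$. It also shows that $G\mapsto\mu_G$ is continuous.

If $f$ depends on finitely many boxes, then so does $T\mapsto\mu^T_\Lambda(f)$. Hence \eqref{Gibbs} passes to the limit, and $\mu_G$ is Gibbs. It is carried by configurations containing $G$. The event in \eqref{tail} is open, so that bound holds under $\mu_G$ for all $y\notin G$. Therefore $S^\circ=G$ almost surely.

For any $T$, the configurations $T_\Lambda$ decrease to $T^\circ$. So \eqref{local} gives
$$
\mu_\Lambda^T\to\mu_{T^\circ}\,,\qquad\Lambda\uparrow X\,.
$$
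Passing to the limit in \eqref{Gibbs}, we find that every Gibbs measure satisfies $\mu=\int\mu_{T^\circ}\,d\mu(T)$.

Thus $\pi\mapsto\int\mu_G\,d\pi$ is an affine bijection from probability measures on $\cG$ to Gibbs measures. Its inverse takes $\mu$ to the law of the core. Extremal measures correspond to point masses. Finally, a continuous injection of the compact space $\cG$ is a homeomorphism onto its image. This completes the proof of Theorem \ref{Th1}.

\subsection{}

Here are two immediate consequences.

Let $\Lambda_n$ exhaust $X$ and let the boundary conditions $T_n$ be arbitrary. Every limit point of the lowest configurations $(T_n)_{\Lambda_n}$ is a ground state. By \eqref{local} and compactness, the measures $\mu^{T_n}_{\Lambda_n}$ converge if and only if these configurations do. The limit is always extremal.

Correlations decay exponentially, uniformly in $G$. Indeed, take $\Lambda=B_{6R}$. By \eqref{tail}, under $\mu_G$ we have $S_\Lambda=G$ on $B_{5R}$, except with probability $O(R^3e^{-\beta R})$. So by \eqref{local}, the covariance of any event in $B_R$ with any event outside $B_{6R}$ is exponentially small in $R$.

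\section{Tilings}

\subsection{}

A tiling determines a surface only up to a shift by $u$. In general, a Gibbs measure on tilings need not come from one on surfaces; the rough phases at $q=1$ are examples. We now show that for $q<1$ it always does.

Assume that $w$ is constant along columns, for instance $w\equiv q$. Given a tiling and a finite set $F$ of columns, pick a representative $T$. Resample its heights in $F$ with probability proportional to the weight, keeping the other heights fixed. By (X3), only finitely many boxes can change. So the result has the law $\mu^T_\Lambda$, for every sufficiently large finite subset $\Lambda$ of these columns. A measure on tilings is Gibbs if it is preserved by all such resamplings.

The tilings given by ground states are those in which no flip decreases the volume. We call them \emph{ground tilings}. Each has a unique representative in the compact set
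$$
\cG_0=\{G\in\cG:\ o\in G,\ \ o+u\notin G\}\,.
$$

\begin{Theorem}\label{Th3}
Every Gibbs measure on tilings is the image of $\int\mu_G\,d\pi(G)$ for a unique probability measure $\pi$ on $\cG_0$, and every such image is Gibbs. In particular, the extremal Gibbs measures on tilings are in bijection with the ground tilings.
\end{Theorem}

\begin{proof}
Let $\nu$ be Gibbs, let $R$ be large, and let $F$ be the set of columns meeting $B_{KR}$. Sample a tiling from $\nu$. Choose its representative $T$ so that the lowest surface with the same heights outside $F$ contains $o$ but not $o+u$, and resample in $F$. This gives a measure $\nu_R$ on configurations whose image is $\nu$.

By Theorem \ref{Th2}, on $B_R$ the measure $\nu_R$ is within $Ce^{-cR}$ of a mixture of the $\mu_G$ with $G\in\cG_0$. Since $\cG_0$ is compact and $G\mapsto\mu_G$ is continuous, a subsequence of the $\nu_R$ converges to such a mixture. The limit gives no mass to $\varnothing$ and $X$, because their cores are not in $\cG_0$. Away from these two points, the passage from configurations to tilings is continuous. So the image of the limit is $\nu$.

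The class of the core modulo $u$ is a function of the tiling, so $\nu$ determines $\pi$. Conversely, letting $\Lambda$ exhaust the columns $F$ in \eqref{Gibbs} shows that the image of any such mixture is Gibbs.
\end{proof}

\subsection{}

Suppose $\nu$ is translation-invariant. Then so is the law of the ground tiling. By (X3), the heights of adjacent columns differ by a bounded amount. Hence the corners in the columns meeting $B_R$ lie in a ball of radius $O(R)$, and there are $O(R)$ of them by Lemma \ref{Lcorn}. The number of these columns is of order $R^2$, so almost surely there are no corners at all.

For a ground state without corners, \eqref{empty} gives $\mu_G=\delta_G$. Thus a translation-invariant Gibbs measure is carried by tilings that admit no flip in either direction, as was claimed in the Introduction.

\section{Dynamics}

\subsection{}

Attach to each box $x$ two independent Poisson clocks, of rates $1$ and $w(x)$. When the first one rings, remove $x$ if it is a maximal element of the current configuration. When the second one rings, add $x$ if it is a corner.

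The rates are bounded and have finite range. So this defines a Feller process $S_t$, which is the limit of the processes that use the clocks in large finite sets only, see \cite{Lig85}. The rates satisfy detailed balance, and Gibbs measures are reversible.

\begin{Theorem}\label{Th4}
For every initial configuration $T$, the law of $S_t$ converges to $\mu_{T^\circ}$ as $t\to\infty$. The invariant measures of the process are exactly the Gibbs measures.
\end{Theorem}

\begin{proof}
Each ring preserves inclusions $S\subset S'$. Indeed, a box of $S$ that is maximal in $S'$ is maximal in $S$, and a corner of $S$ outside $S'$ is a corner of $S'$. Put $G=T^\circ$. No box of $G$ is maximal in a configuration containing $G$, so $G\subset S_t$ for all $t$.

Fix $R$ and set
$$
Y=B_{5R}\setminus G\,,\qquad U=\bigcup_{y\in Y}U_y\,,\qquad H=X\setminus U\,.
$$
Then $H$ is a configuration which contains $G$ and agrees with it on $B_{5R}$. The key point is that $T\cap U$ is \emph{finite}, by the definition of the core.

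Let $S^-_t$ start from $G$ and use only the clocks in $B_{5R}$. Let $S^+_t$ start from $H\cup T$ and use only the clocks in $U$. Then
\begin{equation}\label{sandwich}
S^-_t\subset S_t\subset S^+_t\,.
\end{equation}
The ignored rings do no harm here, because $S^-_t$ equals $G$ outside $B_{5R}$, while $S^+_t$ contains all of $X\setminus U$.

The process $S^-_t$ is a finite irreducible chain, and it converges to $\mu^-=\mu^G_{B_{5R}}$. The process $S^+_t\cap U$ is an irreducible chain on the finite ideals $I$ of $U$. It does not explode, since its total jump rate is at most linear in $|I|$. It is reversible with respect to the weights $\prod_{x\in I}w(x)$. Splitting $I$ into successive caps over the boxes of $Y$, we see that these weights sum to at most $Z^{|Y|}$. So the chain is positive recurrent, and $S^+_t$ converges to the normalized measure $\mu^+$.

The measure $\mu^+$ is the limit of $\mu^H_\Lambda$ for $\Lambda=B_{5R}\cup(U\cap B_L)$ and $L\to\infty$. For these $\Lambda$ we have $H_\Lambda=H$, since each box of $H\cap\Lambda=G\cap B_{5R}$ lies below a box of $G\setminus B_{5R}\subset H\setminus\Lambda$. Thus \eqref{local} applies to both ends of \eqref{sandwich} and gives
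$$
\|\mu^\pm-\mu_G\|_{B_R}\le Ce^{-cR}\,.
$$
It follows that for every $P\subset B_R$, all limit points of $\Prob(P\subset S_t)$ are within $Ce^{-cR}$ of $\mu_G(P\subset S)$. Letting $R\to\infty$ proves the convergence.

If $\mu$ is invariant, then $\mu=\int\mu_{T^\circ}\,d\mu(T)$ by what we have just shown, so $\mu$ is Gibbs.
\end{proof}

\subsection{}

When $w$ is constant along columns, the process descends to tilings. If the core is almost surely nonempty, an invariant measure on tilings can be lifted by placing the core in $\cG_0$, and it is Gibbs by Theorem \ref{Th4}. If the core is empty, the theorem says that every height tends to $-\infty$ in probability, so the crystal melts completely. The stationary states of such a moving surface are a different problem, which we do not address.

\section{Outlook}

\subsection{}

For ideals in $\Z^d$, Lemmas \ref{Lcore}, \ref{Lent}, and \ref{Lpeel} hold with the same proofs, so fluctuations stay close to the corners of the core. However, the bound of Lemma \ref{Lcorn} becomes $R^{d-2}$, and the argument for uniqueness breaks down for $d\ge4$. We expect that in high dimension one ground state can carry several Gibbs measures, because of layering transitions. It would be interesting to find the first dimension in which this happens.

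\subsection{}

Theorem \ref{Th4} gives no rate of convergence. The uniform decay of correlations suggests that the spectral gap proved in \cite{CMT} for plane partitions should hold for all the measures $\mu_G$, uniformly in $G$.

\subsection{}

For skew plane partitions, the correlations are given by the contour integrals of \cite{OR}. We do not know a formula of this kind for three arbitrary infinite diagrams in \eqref{triple}. Such a formula would be a natural tool for the study of $\mu_G$ as $q\to1$.

\end{document}
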